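# Approximating (Unweighted) Integral Multiflow in Trees via Lift-and-Project

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximum integral multiflow problem in a tree with arbitrary edge capacities. Garg, Vazirani and Yannakakis gave a 2-approximation in 1993. We improve on it with a randomized polynomial-time 1.752-approximation. The guarantee holds relative to a constant level of the Lasserre system, so it also bounds the integrality ratio of that relaxation. Our approach is the one that Cheriyan and Gao used for tree augmentation: the decomposition theorem of Karlin, Mathieu and Nguyen lets us apply an exchange argument for integral solutions to fractional ones.

## 1. Introduction

An instance of the *maximum integral multiflow problem in trees* consists of a tree $T$ with positive integer edge capacities $u_e$, and a set $N$ of $n$ *requests*. A request is a pair of nodes, and it *uses* the edges of the path between them. A set of requests is *feasible* if each edge $e$ is used by at most $u_e$ of its members. We seek a feasible set of maximum size, and we denote this size by OPT.

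Garg, Vazirani and Yannakakis [9] showed that the problem is APX-hard even with capacities 1 and 2, and they gave a 2-approximation. Later advances concern variants. When requests have profits, Chekuri, Mydlarz and Shepherd [4] bounded the integrality ratio of the natural LP by 4, and Harb [11] recently lowered the bound to $5/2$. When all capacities are at least $\mu$, Könemann, Parekh and Pritchard [13] obtained the ratio $1+O(1/\mu)$. To our knowledge, the factor 2 for the original problem has not been improved.

**Our results and techniques.** We give a 1.752-approximation for arbitrary capacities (Theorem 6.1).

The starting point is an idea of Cheriyan and Gao [6]. A set of variables may be very large, and yet every feasible solution may have only a few ones in it. The decomposition theorem [12, 15] then turns a Lasserre solution into a distribution over integral solutions on that set, so combinatorial arguments apply to it. Our sets consist of the requests that touch a subtree hanging from an edge of small capacity. The argument that we transfer is an exchange form of the analysis in [9].

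After some preparation, each request is either *short*, meaning that it lies inside one small subtree, or *long*. We show how to route almost the full fractional value of the long requests. We can also route short requests greedily and add long ones afterwards. Both methods may give only half of the optimum, but this case has a useful feature:

> If both methods do badly, then almost every long request is compatible with the greedy solution at one of its two ends.

A third method exploits this. Some subtrees, the *leaders*, sample their local solutions and offer their long requests to the rest. The other subtrees, the *followers*, keep their greedy solutions and accept the offers that fit.

Several ingredients have precedents.

- Cutting light edges and trading off two kinds of links come from work on tree augmentation [1, 8, 10], where local distributions have also been used [7].
- Our swaps follow local search for matroid parity [14, 16]. Short swaps were used to respect linear side constraints in [5].
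- Lemma 7.3 is a form of the correlation gap inequality [2, 3].

Section 2 has notation and two combinatorial lemmas. Sections 3 and 4 present the relaxation, and Section 5 derives a potential function for the edges of large capacity. Section 6 gives the algorithm, Section 7 analyzes it, and Section 8 concludes.

## 2. Preliminaries and notation

**Constants.** Fix $\epsilon>0$ such that $1/\epsilon$ is an integer and is at least 10. Put
$$\ell=8\epsilon^{-2},\quad h=\epsilon^{-3},\quad R=\epsilon^{-4},\quad k_j=\epsilon^{-6j}\ \ (0\le j\le R),\quad \kappa=15\ell k_R/\epsilon .$$
The constants hidden by $O(\cdot)$ are absolute. We write $z_+=\max(z,0)$.

**Multiplicities.** In [9], a request may be routed any number of times. This version reduces to ours with a loss of $O(\epsilon)$ in the ratio. If the LP optimum is at least $n/\epsilon$, round an optimal LP solution down. Otherwise, make $n/\epsilon$ copies of each request.

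**Private leaves and subtrees.** Move each end of each request to a new *private leaf*, attached to the old end by an edge of capacity 1. This changes neither the feasible sets nor the LP.

Root $T$ at an original node. The *apex* of a request is the highest node of its path. Let $T_e$ consist of the edge $e$, its *top edge*, and everything below it. A request *touches* $T_e$ if it has a leaf in $T_e$, and it is *inside* $T_e$ if it has both leaves there.

**Greedy solutions.** Scan the requests inside $T_e$ in order of non-increasing apex depth. Keep each one that preserves feasibility. The result is the *greedy solution* of $T_e$.

**Lemma 2.1** (cf. [9]). *Let $G$ be the greedy solution of $T_e$, and let $\sigma$ be a feasible set of requests touching $T_e$. There is a set $W\subseteq\sigma$ of requests using $e$ such that $G\cup W$ is feasible and $|W|\ge|\sigma|-2|G|$.*

*Proof.* Start with $W=\sigma$. During the scan we keep $G\cup W$ feasible and keep scanned requests out of $W$. By the first property, a rejected request is not in $W$.

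Suppose that $p$ is added to $G$. If $p\in W$, remove it from $W$. Otherwise, consider each of the two downward paths from the apex of $p$. If the path now has an overloaded edge, take the lowest one. Some member of $W$ uses that edge, because $G$ is feasible. Its apex is at least as high as the apex of $p$, so it uses every overloaded edge of the path. Remove it from $W$.

Each addition to $G$ removes at most two members of $W$. At the end, no member of $W$ is inside $T_e$. □

In particular, a feasible set of requests inside $T_e$ has size at most $2|G|$.

**Lemma 2.2.** *In polynomial time we can delete some requests and rearrange the tree, without changing the feasibility of sets of remaining requests, so that:*

1. *all deleted requests use edges from a set of total capacity at most $\epsilon\,\mathrm{OPT}$;*
2. *for each edge $e$ of the new tree, a feasible set has at most $3u_e/\epsilon$ requests touching $T_e$.*

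*Proof.* Scan the edges from the bottom up. At $e$, compute the greedy solution $G$ of the current $T_e$. If $u_e\le\epsilon|G|$, delete $e$ and all requests using it, thereby detaching the subtree below $e$.

The detached subtrees are disjoint, so their greedy solutions together are feasible. This proves (1). If $e$ is kept, a feasible set has at most $u_e$ requests using $e$ and at most $2|G|<2u_e/\epsilon$ requests inside $T_e$. This proves (2). Finally, identify the roots of all detached subtrees with the root of $T$. □

## 3. The initial LP

We start from the natural relaxation:
$$(LP_0)\qquad \max\sum_{p\in N}x_p\quad\text{subject to}\quad \sum_{p\text{ uses }e}x_p\le u_e\ \ \forall e,\qquad 0\le x\le1 .$$
The requests with $x_p=1$ in any solution form a feasible set. Thus Lemma 2.2(2) bounds the number of ones that a solution can have on the remaining requests touching a subtree.

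The initial LP is too weak for our analysis. Take a star with three unit edges and a request between each pair of leaves. Then $(LP_0)$ has value $3/2$ and $\mathrm{OPT}=1$. On many copies of this star, Theorem 7.2 would fail for solutions of $(LP_0)$.

## 4. Lasserre tightening and its properties

The level-$t$ tightening $\mathrm{Las}_t(LP_0)$ consists of the vectors $(y_I)$ with $y_\emptyset=1$ for which the following matrices are positive semidefinite:

- $(y_{I\cup I'})_{|I|,|I'|\le t+1}$;
- $\big(\sum_p a_py_{I\cup I'\cup\{p\}}-b\,y_{I\cup I'}\big)_{|I|,|I'|\le t}$, for each constraint $a^Tx\ge b$ of $(LP_0)$.

We use it only through the following result.

**Theorem 4.1** ([12]; see [15, Theorem 2]). *Suppose that every solution of $(LP_0)$ has at most $\kappa$ ones in $J\subseteq N$, and let $t>\kappa$. Then each $y\in\mathrm{Las}_t(LP_0)$, restricted to the coordinates of level $t-\kappa$, is a convex combination of vectors $z\in\mathrm{Las}_{t-\kappa}(LP_0)$ that are 0/1 on $J$. Each such $z$ satisfies $z_I=\prod_{p\in I}z_p$ for $I\subseteq J$ with $|I|\le t-\kappa$.*

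Set $t=2\kappa+1$. Let $\mathrm{SDP}\ge\mathrm{OPT}$ be the optimum of $\mathrm{Las}_t(LP_0)$ for the original instance. If $\mathrm{OPT}\le\kappa$, enumeration solves the instance, and Theorem 4.1 with $J=N$ gives $\mathrm{SDP}=\mathrm{OPT}$. From now on, assume that $\mathrm{OPT}>\kappa$ and that Lemma 2.2 has been applied.

**Local systems.** A *$j$-subtree* is a subtree $T_e$ such that $u_e\le k_j$ and all edges above $e$ have capacity greater than $k_j$. The $j$-subtrees partition the private leaves, and each lies in a $(j+1)$-subtree.

For a family $\mathcal B$ of subtrees, let $J(\mathcal B)$ be the set of remaining requests that touch one of them. A *local system* consists of:

- a solution $y$ of $(LP_0)$ on the remaining requests;
- for every family $\mathcal B$ of at most $5\ell$ $R$-subtrees, a distribution over the feasible subsets of $J(\mathcal B)$.

The distributions must have marginals $y$ and must agree under restriction. The *value* of the system is $Y=\sum_py_p$.

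**Lemma 4.2.** *A local system with $Y\ge(1-\epsilon)\,\mathrm{SDP}$ can be computed in polynomial time.*

*Proof.* Let $y^*$ be an optimal Lasserre solution. By Lemma 2.2(2), every solution of $(LP_0)$ has at most $\kappa$ ones in $J(\mathcal B)$. Theorem 4.1 therefore gives a random feasible set $\sigma\subseteq J(\mathcal B)$ with $\Pr[I\subseteq\sigma]=y^*_I$ for all $I\subseteq J(\mathcal B)$ of size at most $\kappa$.

Since $|\sigma|\le\kappa$, these equations determine the distribution, by inclusion–exclusion. Hence the distributions agree under restriction. By Lemma 2.2(1), the deleted requests have total $y^*$-value at most $\epsilon\,\mathrm{OPT}$. So a local system of the stated value exists.

The local systems are the solutions of a linear program of polynomial size, and we compute an optimal one. □

Fix this system, and note that $Y\ge k_R$. By restriction, it gives consistent distributions for all families of at most $5\ell$ $j$-subtrees. A *sample* of a $j$-subtree is a draw from its distribution.

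**Pieces and blocks.** Given $j<R$, write $k=k_j$ and $K=k_{j+1}$. Call the $j$-subtrees *pieces* and the $(j+1)$-subtrees *blocks*. An edge outside all blocks is *high*, and its capacity exceeds $K$.

A request is *short* if it is inside a piece, *long* if its leaves are in different blocks, and *intermediate* otherwise. A long request has two *legs*, namely the parts of its path in its two blocks. We say that a leg is in the piece that contains its leaf.

For a block $B$, take independent samples $\sigma^0,\dots,\sigma^h$. Let $X_b^s$ count the long requests of $\sigma^s$ that touch the piece $b\subseteq B$, and define
$$D_B=\sum_{b\subseteq B}\max_s X_b^s-\max_s\sum_{b\subseteq B}X_b^s\ \ge 0 .$$
When $D_B$ is small, one sample nearly dominates all the others in every piece at once. This will allow different pieces to use different samples.

**Lemma 4.3.** *For some $j<R$, the intermediate requests have total $y$-value at most $3\epsilon Y$, and $\sum_B\mathbb E D_B\le3\epsilon Y$.*

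*Proof.* For an $i$-subtree $b$, let $U_b$ count the requests of a sample that use its top edge. Let $U_b^0,\dots,U_b^h$ be independent copies of $U_b$, and put
$$\Lambda_i=\sum_{i\text{-subtrees }b}\big(\mathbb E U_b+\mathbb E\max_sU_b^s\big).$$
A request uses at most two of these top edges, so $0\le\Lambda_i\le2(h+2)Y$.

Fix $j$ and a sample of a block $B$. We have $U_b\ge X_b$ for its pieces, and $U_B=\sum_bX_b$. Moreover, $\sum_bU_b-U_B$ is twice the number of intermediate requests in the sample. Hence
$$\Lambda_j-\Lambda_{j+1}\ge 2y(\text{intermediate})+\sum_B\mathbb E D_B .$$
For some $j<R$, the left side is at most $2(h+2)Y/R\le3\epsilon Y$. □

Fix such a $j$, and delete the intermediate requests from all samples. Let $S$ and $L$ be the total $y$-values of the short and the long requests. Then
$$S+L\ge(1-3\epsilon)Y. \tag{1}$$

**Free legs.** Let $G_b$ be the greedy solution of the piece $b$. Put $G=\bigcup_bG_b$ and $g=|G|$.

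Given a sample, apply Lemma 2.1 to its requests touching $b$, breaking ties in a fixed way. The legs in $b$ of the requests in the resulting set $W$ are called *free*. Let $F$ be the expected number of free legs, summed over all pieces. A long request touches two pieces and a short request touches one, so
$$F\ge 2L+S-2g. \tag{2}$$

**Local experiments.** A *local experiment* reveals the samples of at most $5\ell$ blocks, one at a time. Each is drawn from its conditional distribution given the earlier ones. The choice of the next block may depend on earlier outcomes and on independent coins.

By consistency, the probability of a sequence of outcomes equals its probability under the joint distribution of the blocks revealed. In particular, it does not depend on the order in which they are revealed.

## 5. Potential function for the high edges

We replace the constraints of the high edges by a small number of penalty terms.

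**Lemma 5.1.** *We can compute a family $\mathcal Q$ of at most $100Y/(\epsilon K)$ sets of long requests, and integers $u_Q>K$, such that:*

1. *$y(Q)\le(1+\epsilon/4)u_Q$ for each $Q\in\mathcal Q$;*
2. *a set $Z$ of long requests respects all high edges if $|Z\cap Q|\le u_Q$ for each $Q\in\mathcal Q$.*

*Proof.* List the leaves of the long requests in depth-first order, and give each leaf the $y$-value of its request. Split the list greedily into segments of weight at most $w=\epsilon K/8$. Two consecutive segments together weigh more than $w$, so there are $s\le4Y/w+1$ segments.

Consider a high edge $e$ with a listed leaf below it. Let $a\le b$ be the indices of the segments containing the first and last such leaves. Let $Q_{ab}$ consist of the long requests that have a leaf in segment $a$ or $b$, or have exactly one leaf in the segments strictly between them.

This set contains every long request using $e$. Each of its other members has a leaf in segment $a$ or $b$, so $y(Q_{ab})\le u_e+2w$. Let $u_Q$ be the least capacity among the edges that give rise to $Q$. Then (1) and (2) hold.

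The leaf sets of subtrees form a laminar family, so no two pairs satisfy $a<a'<b<b'$. The pairs with $a<b$ thus form an outerplanar graph on $s$ vertices. Including the pairs with $a=b$, there are at most $3s$ pairs. Since $Y\ge K$, we have $3s\le100Y/(\epsilon K)$. □

Put $a_Q=(1-\epsilon/2)u_Q$, so that $(1-\epsilon)y(Q)\le a_Q$. Define
$$\pi_Q(z)=\frac{(z-a_Q)_+^2}{2\epsilon u_Q},\qquad \Pi(Z)=\sum_{Q\in\mathcal Q}\pi_Q(|Z\cap Q|),\qquad \Psi(Z)=|Z|-\Pi(Z).$$
The function $\Psi$ is our potential function.

To *trim* $Z$, delete members of each $Q$ in turn until at most $u_Q$ remain. By the AM–GM inequality, $(z-u_Q)_+\le\pi_Q(z)$. Hence the trimmed set respects all high edges and has size at least $\Psi(Z)$.

## 6. Algorithm

Put
$$\beta=\tfrac49,\qquad \varphi=(1-\beta)(1-e^{-\beta})=0.19934\ldots,\qquad \rho=\frac{2-3\varphi}{1-\varphi}<1.7511 .$$

**Theorem 6.1.** *For every fixed $\epsilon$, a randomized polynomial-time algorithm finds a feasible set of expected size at least $(1/\rho-O(\epsilon))\,\mathrm{SDP}$. In particular, maximum integral multiflow in trees has a randomized 1.752-approximation, and a constant level of the Lasserre system has integrality ratio at most 1.752.*

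### 6.1. Swaps

Let $H$ be either $\emptyset$ or $G$. A set $Z$ of long requests is *admissible* if $Z\cup H$ respects the capacities of all edges in blocks.

The procedure $\mathrm{Swap}(H)$ starts with $Z=\emptyset$. While there is an admissible $Z'$ with $|Z\triangle Z'|\le\ell$ and $\Psi(Z')\ge\Psi(Z)+\epsilon/n$, it replaces $Z$ by $Z'$. It then trims $Z$ and returns $Z\cup H$. There are at most $n^2/\epsilon$ iterations.

### 6.2. Leaders and followers

The procedure $\mathrm{Lead}$ has four steps. All random choices are independent.

1. Each block draws $h$ samples and labels each of them *leading* with probability $\beta$. Each piece picks one of the $h$ samples of its block uniformly at random. The pieces that pick the same sample form a *group*. A piece is a *leader* if its sample is leading, and a *follower* otherwise.

2. A leader $b$ takes the short requests of its sample that are inside $b$. It *offers* the long requests of its sample that touch $b$. A follower $b$ takes $G_b$. Let $H$ be the set of all short requests taken.

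3. In a block $B$, the sets of legs that fit in the capacities left by $H$ form a laminar matroid. Let $r_B$ be its rank function. Let $O_B$ consist of the legs in $B$ of the requests offered by leaders of $B$. Let $A_B$ consist of the legs, in followers of $B$, of the requests offered by leaders of other blocks. Choose a basis of $O_B$ and extend it to a basis of $O_B\cup A_B$.

4. Let $Z$ consist of the requests that are offered by a leader, have their other leg in a follower, and have both legs in the chosen bases. Trim $Z$ and return $Z\cup H$.

### 6.3. Algorithm in summary

> Apply Lemma 2.2 and compute a local system by Lemma 4.2.
>
> For each $j<R$, form the pieces, the blocks and the family $\mathcal Q$. Run $\mathrm{Swap}(\emptyset)$, $\mathrm{Swap}(G)$ and $\mathrm{Lead}$.
>
> Return the largest set found.

Every set found is feasible, and the running time is polynomial for fixed $\epsilon$. We analyze the run for the index $j$ of Lemma 4.3.

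## 7. Analysis of the algorithm

### 7.1. Swaps recover the long requests

**Lemma 7.1.** *Let $X$ and $X'$ be sets of legs in a block, each fitting in given capacities. There is a matching between $X$ and $X'$ such that any subset of the disjoint union $X\sqcup X'$ with at most one leg from each matched pair also fits.*

*Proof.* Scan the nodes from the bottom up. At each node, match as many of the unmatched legs through it as possible.

Consider an edge $e$ just after its lower end has been scanned. The unmatched legs using $e$ all belong to the same set. So the number of pairs formed below $e$, plus the number of these unmatched legs, is the larger of the loads of $X$ and $X'$ on $e$. This number bounds the load of the subset. □

**Theorem 7.2.** *$\mathrm{Swap}(\emptyset)$ returns at least $L-O(\epsilon)Y$ requests. $\mathrm{Swap}(G)$ returns at least $S+L-g-O(\epsilon)Y$ requests.*

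*Proof.* Call a leg of a sampled long request *usable* if $H=\emptyset$, or if $H=G$ and the leg is free. The usable legs in a block depend only on the sample of that block, and they fit in the capacities left by $H$.

Let $M$ consist of the requests with two usable legs. A local experiment on two blocks decides whether $p\in M$. Put $x_p=\Pr[p\in M]\le y_p$ and $m=\sum_px_p$.

If $H=\emptyset$, then $m=L$. If $H=G$, then $x_p+y_p$ is at least the expected number of free legs of $p$. So (2) gives $m\ge F-L\ge S+L-2g$. It therefore suffices to prove that the final set $Z$, before trimming, satisfies
$$\Psi(Z)\ge m-O(\epsilon)Y. \tag{3}$$

*A family of swaps.* In each block, use Lemma 7.1, with fixed tie-breaking, to match the legs of $Z$ with the usable legs. Form a bipartite graph on the disjoint union $Z\sqcup M$ by joining requests with matched legs. It has maximum degree two. Discard each vertex of $M$ independently with probability $\epsilon$.

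We examine this graph only through local experiments. Starting at a member of $Z$, or at a potential member of $M$, explore its component until the component is complete or has more than $\ell$ vertices. This reveals at most $2(\ell+3)$ blocks. Define the *outcome* as follows.

- If the start is a vertex of the graph and its component has at most $\ell$ vertices, the outcome is that component.
- If the start is in $Z$ and its component is larger, the outcome is the start alone.
- Otherwise there is no outcome.

For a set $C$, let $\theta_C$ be the probability that an exploration started at a member of $C$ has outcome $C$. This does not depend on the member chosen. Indeed, if $|C|\ge2$, all such explorations inspect the same blocks and coins, only in different orders.

When $\theta_C>0$, remove from $Z$ the $Z$-vertices of $C$ and add the $M$-vertices of $C$. By Lemma 7.1, the result $Z_C$ is admissible. Also $|Z\triangle Z_C|\le\ell$.

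For each $Z$-vertex $z$ and each potential $M$-vertex $p$, we claim that
$$\sum_{C\ni z}\theta_C=1,\qquad (1-2\epsilon)x_p\le\sum_{C\ni p}\theta_C\le(1-\epsilon)x_p. \tag{4}$$
Only the lower bound needs an argument. Before tossing the coins, reveal the graph for $\ell/2$ steps in both directions from $p$. Together with the exploration, this uses at most $5\ell$ blocks. If the component of $p$ has more than $\ell$ vertices, then in one direction the next $\ell/4$ vertices of $M$ all survive. Given $p\in M$, this has probability at most $2(1-\epsilon)^{\ell/4}\le\epsilon$. This proves (4).

*The change in the penalty.* Fix $Q\in\mathcal Q$ and drop the subscript from $a_Q$, $u_Q$ and $\pi_Q$. Write $z=|Z\cap Q|$, $d=(z-a)_+$ and $\Delta_C=|Z_C\cap Q|-z$. By (4) and $(1-\epsilon)y(Q)\le a$,
$$\sum_C\theta_C\Delta_C\le a-z,\qquad \sum_C\theta_C\Delta_C^2\le\ell(z+a)\le\ell(2u+d).$$
The function $\pi$ satisfies
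$$\pi(z+\Delta)\le\pi(z)+\pi'(z)\Delta+\frac{\Delta^2}{2\epsilon u},\qquad \pi'(z)\ge0,\qquad \pi'(z)(a-z)=-2\pi(z).$$
Using $\ell d\le d^2+\ell^2/4$ and $u\ge\ell$, we obtain
$$\sum_C\theta_C\big(\pi(z+\Delta_C)-\pi(z)\big)\le-2\pi(z)+\frac{\ell}{\epsilon}+\frac{\ell d}{2\epsilon u}\le-\pi(z)+\frac{2\ell}{\epsilon}.$$

*Local optimality.* No swap increases $\Psi$ by $\epsilon/n$ or more, and (4) gives $\sum_C\theta_C\le2n$. Hence
$$2\epsilon\ge\sum_C\theta_C\big(\Psi(Z_C)-\Psi(Z)\big)\ge(1-2\epsilon)m-|Z|+\Pi(Z)-\frac{2\ell|\mathcal Q|}{\epsilon}.$$
By Lemma 5.1 and $K\ge\epsilon^{-6}$, the last term is $O(\epsilon)Y$. This proves (3). □

### 7.2. Followers accept many offers

**Lemma 7.3** (cf. [2, 3]). *Let $f$ be a nonnegative monotone submodular function, and let $W_1,\dots,W_q$ be jointly distributed random sets. Let $A_1,\dots,A_q$ be independent, where $A_i$ is drawn from the distribution of $W_i$ with probability $\beta$ and is empty otherwise. Then*
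$$\mathbb E f\Big(\bigcup_iA_i\Big)\ge(1-e^{-\beta})\,\mathbb E f\Big(\bigcup_iW_i\Big).$$

*Proof.* Let $A(s)$ be the union when $\beta$ is replaced by $s$, taken independently of the $W_i$. Let $A^{-i}(s)$ omit its $i$th set, and put $\phi(s)=\mathbb E f(A(s))$. Then
$$\phi'(s)=\sum_i\mathbb E\big[f(A^{-i}(s)\cup W_i)-f(A^{-i}(s))\big]\ge\sum_i\mathbb E\big[f(A(s)\cup W_i)-f(A(s))\big].$$
By submodularity and monotonicity, the right side is at least $\mathbb E f(\bigcup_iW_i)-\phi(s)$. Integrate from $0$ to $\beta$. □

**Theorem 7.4.** *The expected size of the output of $\mathrm{Lead}$ is at least $\beta S+(1-\beta)g+\varphi F-O(\epsilon)Y$.*

*Proof.* A piece is a leader with probability $\beta$, independently of the contents of its sample. So $\mathbb E|H|=\beta S+(1-\beta)g$. It remains to bound $\mathbb E|Z|$ and $\mathbb E\,\Pi(Z)$, for $Z$ before trimming.

*The number of accepted offers.* Put $f_B(X)=r_B(O_B\cup X)-r_B(O_B)$. The basis chosen in $B$ contains $f_B(A_B)$ legs of $A_B$. The request of such a leg enters $Z$ unless its other leg was left out of the basis in its leader's block. Thus
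$$|Z|\ge\sum_Bf_B(A_B)-\sum_B\big(|O_B|-r_B(O_B)\big). \tag{5}$$

Fix $B$. For the analysis, draw one more sample $\sigma^0$ of $B$, and define $D_B$ from $\sigma^0$ and the $h$ samples of Step 1. Let $W$ consist of the legs of $\sigma^0$ in the followers of $B$. Let $W^*\subseteq W$ consist of the free ones.

**Claim.** *Deleting at most $D_B$ legs from $O_B\cup W^*$ makes it independent.*

The set already fits on the edges in pieces. In a leader, its legs and the short requests taken there come from one sample. In a follower, its legs are free.

Choose $s^*$ to maximize $\sum_bX_b^{s^*}$. The set has at most $\max_sX_b^s$ legs in the piece $b$. Delete legs until at most $X_b^{s^*}$ remain in each $b$. This deletes at most $D_B$ legs. Any edge of $B$ outside the pieces carries no short request, and its load is now at most its load under $\sigma^{s^*}$. This proves the claim.

The claim gives
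$$|O_B|-r_B(O_B)\le D_B,\qquad f_B(W)\ge|W^*|-D_B. \tag{6}$$

Now condition on the division of every block into groups, and on the $h$ samples and labels of $B$. This fixes $f_B$ and the followers of $B$. The groups of the other blocks contribute independently to $A_B$, and each of them leads with probability $\beta$.

For such a group $\gamma$, let $W_\gamma$ consist of the legs in $W$ whose requests have their other leaf in a piece of $\gamma$. The distribution for $B$ agrees with the distribution for the block of $\gamma$ on the requests that touch both. So, when $\gamma$ leads, its contribution is distributed as $W_\gamma$. Since $W=\bigcup_\gamma W_\gamma$, Lemma 7.3 gives
$$\mathbb E f_B(A_B)\ge(1-e^{-\beta})\,\mathbb E f_B(W).$$

Remove the conditioning. Each piece is a follower with probability $1-\beta$, independently of $\sigma^0$. Hence the sets $W^*$ have total expected size $(1-\beta)F$. By (5), (6) and Lemma 4.3,
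$$\mathbb E|Z|\ge\varphi F-2\sum_B\mathbb E D_B\ge\varphi F-6\epsilon Y.$$

*The penalty.* Fix $Q\in\mathcal Q$. Let $V_B$ count the offers of members of $Q$ made by leaders of $B$, and put $V=\sum_BV_B$. Then $|Z\cap Q|\le V$, and
$$\mathbb E V=2\beta\,y(Q)\le(1-\epsilon)y(Q)\le a_Q.$$

Given the samples and labels of $B$, its pieces contribute independently to $V_B$, each at most $k$. So the expected conditional variance of $V_B$ is at most $k\,\mathbb E V_B$. The conditional mean of $V_B$ is an average of $h$ independent, identically distributed variables in $[0,K]$. Its variance is therefore at most $(K/h)\,\mathbb E V_B$.

The blocks are independent, so $\operatorname{Var}V\le(k+K/h)u_Q$. It follows that
$$\mathbb E\,\pi_Q(V)\le\frac{\operatorname{Var}V}{2\epsilon u_Q}\le\frac{k+K/h}{2\epsilon}.$$
Summing over $\mathcal Q$ gives
$$\mathbb E\,\Pi(Z)\le\frac{50Y}{\epsilon^2}\Big(\frac kK+\frac1h\Big)=O(\epsilon)Y. \qquad\square$$

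### 7.3. Proof of Theorem 6.1

Let $\alpha$ be the expected size of the output. By Theorems 7.2 and 7.4 and inequality (2), the following hold up to additive errors of $O(\epsilon)Y$:
$$\alpha\ge L,\qquad \alpha\ge S+L-g,\qquad \alpha\ge\beta S+(1-\beta)g+\varphi(2L+S-2g).$$
Multiply these by the positive numbers $\beta-\varphi$, $1-\beta-2\varphi$ and $1$, respectively, and add. The terms in $g$ cancel, leaving
$$(2-3\varphi)\,\alpha\ge(1-\varphi)(S+L)-O(\epsilon)Y.$$
By (1) and Lemma 4.2, $\alpha\ge(1/\rho-O(\epsilon))\,\mathrm{SDP}$. Since $\rho<1.7511$, a sufficiently small fixed $\epsilon$ gives the ratio 1.752. □

## 8. Conclusions

We have shown that the factor 2 for maximum integral multiflow in trees can be beaten. Local integrality enters the proof in three places: the bound (2) on free legs, the construction of swaps, and the comparison between a follower's incoming offers and its own sample. The sets of variables involved have unbounded size, and the decomposition theorem applies because they contain few ones.

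The level of the relaxation, and with it the exponent of the running time, is a very large constant. We do not know whether the ratio is tight for the algorithm. Our result does not cover arbitrary profits, since Lemmas 2.1, 2.2 and 5.1 rely on counting requests.
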